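\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand\rr{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}

\begin{document}
\title[Alexandrov--Fenchel inequalities for nonconvex domains]{Alexandrov--Fenchel inequalities for nonconvex domains and the mass of graphical hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Alexandrov--Fenchel inequalities for the curvature integrals of a convex body are conjectured to hold for all $k$-convex domains in $\rr^n$. We prove the isoperimetric case of this conjecture for all $n$ and $k$: among $k$-convex domains of given volume, the ball is the unique minimizer of the integral of the $k$-th mean curvature. There is no assumption of star-shapedness and no restriction on the topology. We also prove all of the remaining inequalities with the lower order integral replaced by its infimum over enclosing domains. This extends the Minkowski inequality for outward-minimizing hypersurfaces to every order. As an application, we obtain a sharp Penrose inequality and a flat-norm stability theorem for the Gauss--Bonnet--Chern mass of graphs whose curvatures lie in the corresponding G\aa rding cone.
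\end{abstract}
\maketitle

\section{Introduction}

The Alexandrov--Fenchel inequalities say that, among convex bodies with one curvature integral prescribed, the ball minimizes all curvature integrals of higher order \cite{Schneider}. Let $p_k$ be the $k$-th elementary symmetric function of the principal curvatures of the boundary of $\Omega\subset\rr^n$, normalized to be $1$ on the unit sphere, and let $\omega=|S^{n-1}|$. For $0\le k\le n-2$ set
\begin{equation}\label{eq:radii}
r_k(\Omega)=\left(\frac1\omega\int_{\partial\Omega}p_k\right)^{\frac1{n-1-k}},\qquad
r_{-1}(\Omega)=\left(\frac{n|\Omega|}{\omega}\right)^{\frac1n}.
\end{equation}
Each of these numbers equals the radius when $\Omega$ is a ball, and the inequalities read
\begin{equation}\label{eq:AF}
r_l(\Omega)\le r_k(\Omega)\qquad\text{for }-1\le l<k\le n-2 .
\end{equation}
The isoperimetric inequality, which is the case $k=0$, needs no convexity. How much convexity do the others need? A long-standing conjecture asserts that it is enough for $\Omega$ to be \emph{$k$-convex}, meaning that $p_1,\dots,p_k\ge0$ on $\partial\Omega$.

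The question is closely tied to the mass of graphical hypersurfaces. G.~Lam \cite{Lam} bounded the ADM mass of a graph of nonnegative scalar curvature from below by a weighted integral of the mean curvature of a level set. The Minkowski inequality $r_0\le r_1$ converts this bound into the Penrose inequality. L.-H.~Huang and D.~Lee \cite{HL} used the same two ingredients to prove that the positive mass theorem for graphs is stable in the flat norm. They had to assume that the level sets are strictly mean-convex and outward-minimizing, in order to apply the Minkowski inequality. For the Gauss--Bonnet--Chern masses of Y.~Ge, G.~Wang and J.~Wu \cite{GWW} one needs \eqref{eq:AF} with $k\ge3$, and then even the outward-minimizing case has been unavailable.

Several cases of the conjecture are known. N.~Trudinger \cite{Tr94} proposed a proof based on prescribed curvature equations for graphs over $\Omega$, but the argument is incomplete (see \cite{GL,CW13}). P.~Guan and J.~Li \cite{GL} proved \eqref{eq:AF} for star-shaped $k$-convex domains, using the inverse curvature flows of C.~Gerhardt \cite{Gerhardt} and J.~Urbas \cite{Urbas}. Under the stronger assumption of $(k+1)$-convexity, S.-Y.~A.~Chang and Y.~Wang \cite{CW13} proved the inequalities with nonsharp constants. Under the same assumption, the sharp inequality for $l=-1$ is due to Chang and Wang \cite{CW14} for $k\le2$ and to G.~Qiu \cite{Qiu} in general. When $k=1$, the weak inverse mean curvature flow of G.~Huisken and T.~Ilmanen \cite{HI} is available. With it, Huisken and A.~Freire and F.~Schwartz \cite{FS} treated outward-minimizing domains. V.~Agostiniani, M.~Fogagnolo and L.~Mazzieri \cite{AFM} gave a proof by potential theory, which also covers $l=-1$ for all mean-convex domains. Recent preprints of J.~Li and X.~Li \cite{LL1,LL2} address the Minkowski inequality for surfaces and under a higher convexity assumption. To our knowledge, for general $k\ge2$ none of the sharp inequalities \eqref{eq:AF} was known for arbitrary $k$-convex domains.

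In this paper we settle the case $l=-1$. Throughout, $n\ge3$, and a \emph{domain} is a nonempty bounded open set with smooth boundary, not necessarily connected. Our results apply to all domains, with the following convention: in \eqref{eq:radii}, we integrate only over the part of $\partial\Omega$ where $p_1,\dots,p_k>0$. This does not change $r_k(\Omega)$ when $\Omega$ is $k$-convex.

\begin{theorem}\label{th:volume}
Let $1\le k\le n-2$. Every domain $\Omega\subset\rr^n$ satisfies $r_{-1}(\Omega)\le r_k(\Omega)$, with equality only for a ball. In particular, every $k$-convex domain satisfies
\[
\frac1\omega\int_{\partial\Omega}p_k\ \ge\ \left(\frac{n|\Omega|}{\omega}\right)^{\frac{n-1-k}{n}}.
\]
\end{theorem}

This follows from a stronger statement. For $0\le l\le n-3$ define
\[
r_l^*(\Omega)=\inf\{\,r_l(\Omega'):\ \Omega'\supset\overline\Omega\text{ is a strictly $(l+1)$-convex domain}\,\}.
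\]

\begin{theorem}\label{th:main}
Let $0\le l<k\le n-2$. Every domain $\Omega\subset\rr^n$ satisfies
\[
r_l^*(\Omega)\le r_k(\Omega).
\]
Consequently, \eqref{eq:AF} holds for a $k$-convex domain in each of the following cases.
\begin{enumerate}[(a)]
\item $l=0$, and $\partial\Omega$ is outward-minimizing.
\item There is a smooth $(k+1)$-convex function $u$, defined on a convex open set containing $\overline\Omega$, with $u=0$ and $\partial_\nu u>0$ on $\partial\Omega$.
\end{enumerate}
In case (b), equality holds only for a ball.
\end{theorem}

Case (a) is the inequality of Huisken and Freire--Schwartz at every order. Case (b) contains the strictly $k$-convex star-shaped domains of Guan and Li. It also contains the regular compact sublevel sets of admissible functions on a convex domain, which are the sets that arise in symmetrization for Hessian equations \cite{Tso,Tr97}. We do not prove the whole conjecture. For $l\ge0$ a domain can have $r_l^*<r_l$, as happens for two nearby thin plates, and for such domains our method does not give \eqref{eq:AF}.

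Section \ref{se:graphs} returns to graphs. There we prove a sharp Penrose inequality for the mass associated with the $(k+1)$-th mean curvature of a graph. When $n>2k+2$ we also show that graphs of small mass are close to a hyperplane in the flat norm. For $k=1$ this is the conclusion of \cite{HL} in dimensions $n\ge5$, without the assumptions on the level sets.

Here is the idea of the proof. The flow used by Guan and Li becomes singular for domains that are not star-shaped, and we do not try to continue it weakly in $\rr^n$. We pass instead to a very tall cone over $\Omega$ in $\rr^{n+1}$. By solving a prescribed curvature equation we find a smooth, star-shaped, $(k+1)$-convex hypersurface that encloses the cone and whose total $k$-th curvature is, to leading order, at most that of the cone (Proposition \ref{pr:enclosure}). The flow of this hypersurface is smooth for all time, although its horizontal slices may change topology. It remains to see that the slices obey the monotonicity formula with the constant of $\rr^n$ and not that of $\rr^{n+1}$. This comes from a refinement of Newton's inequality whose error term is almost a divergence (Lemma \ref{le:Newton}).

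Adding a dimension in order to regularize a flow is an idea we take from \cite{HI}. The use of a curvature equation in $\rr^{n+1}$ to study domains in $\rr^n$ goes back to \cite{Tr94}, and the monotone quantities are localized versions of those in \cite{GL}.

\section{Background on $k$-convex hypersurfaces}\label{se:background}

Let $A$ be a symmetric endomorphism of $\rr^d$, and let $\sigma_m=\sigma_m(A)$ be the $m$-th elementary symmetric function of its eigenvalues. The Newton tensors are defined by $T_{-1}=0$ and $T_m=\sigma_mI-AT_{m-1}$. They satisfy
\[
\tr T_m=(d-m)\sigma_m,\qquad \tr(AT_{m-1})=m\sigma_m,\qquad T_m(\xi,\xi)=\sigma_m(A|_{\xi^\perp}),
\]
where $\xi$ is a unit vector and $A|_{\xi^\perp}$ is the restriction of $A$ as a quadratic form.

Let $\Gamma_m=\{A:\sigma_1,\dots,\sigma_m>0\}$. This is an open convex cone whose closure is $\{\sigma_1,\dots,\sigma_m\ge0\}$. We use the following standard facts \cite{CNS3}. If $A\in\Gamma_m$, then $T_0,\dots,T_{m-1}$ are positive definite and $A|_{\xi^\perp}\in\Gamma_{m-1}$. If in addition $B\ge A$, then $B\in\Gamma_m$, and both $\sigma_m$ and $\sigma_m/\sigma_{m-1}$ are at least as large at $B$ as at $A$. We write $\sigma_m^+$ for the continuous function that equals $\sigma_m$ on $\Gamma_m$ and vanishes elsewhere.

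\begin{definition}
The shape operator of a hypersurface is $A=D\nu$, where $\nu$ is the outward unit normal. The hypersurface, or the domain it bounds, is \emph{$m$-convex} if $A\in\overline\Gamma_m$ everywhere, and \emph{strictly $m$-convex} if $A\in\Gamma_m$ everywhere. A function $u$ is \emph{$m$-convex} if $D^2u\in\overline\Gamma_m$. The boundary $\partial\Omega$ is \emph{outward-minimizing} if $|\partial\Omega|\le|\partial\Omega'|$ for all domains $\Omega'\supset\Omega$.
\end{definition}

For a domain in $\rr^n$ we have $p_m=\sigma_m/\binom{n-1}{m}$, so our convention is
\[
r_m(\Omega)^{n-1-m}=\frac{1}{\binom{n-1}{m}\omega}\int_{\partial\Omega}\sigma_m^+ .
\]

Now let $S=\partial U$ be a closed hypersurface in $\rr^{n+1}$. Write the position vector as $X=(x,z)\in\rr^n\times\rr$, and set
\[
y=\langle\nu,e_{n+1}\rangle,\qquad E=\nabla z,\qquad U^z=\{x:(x,z)\in U\}.
\]
Then $|E|^2=1-y^2$, $\nabla E=-yA$ and $\nabla y=AE$. If $z$ is a regular value of the height on $S$, the boundary of the slice $U^z$ has shape operator $|E|^{-1}A|_{E^\perp}$. In particular, the regular slices of a strictly $(m+1)$-convex domain are strictly $m$-convex. The tensors $T_m$ are divergence free \cite{Reilly}.

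\begin{lemma}\label{le:identities}
Let $\eta=\eta(z)$ and $h=h(y)$ be smooth. For $1\le m\le n$,
\begin{align}
(n-m+1)\int_S\sigma_{m-1}&=m\int_S\sigma_m\langle X,\nu\rangle,\label{eq:Minkowski}\\
\int_S\eta h'\,T_m(E,E)&=\int_S\eta\big((1-y^2)h'-myh\big)\sigma_m+\int_S\eta'h\,T_{m-1}(E,E),\label{eq:vertical}\\
\int_S\eta(n-m+my^2)\sigma_{m-1}&=m\int_S\eta\sigma_m\langle x,\nu\rangle\label{eq:horizontal}\\
&\qquad+\int_S\eta'\big(yT_{m-2}(E,E)-T_{m-1}(E,x^\top)\big).\notag
\end{align}
If $S$ moves with outward normal speed $v$, then for $m\ge0$,
\begin{equation}\label{eq:variation}
\frac{d}{dt}\int_S\eta\sigma_m=\int_Sv\big[(m+1)\eta\sigma_{m+1}+(m+1)\eta'y\sigma_m-\eta''T_{m-1}(E,E)\big].
\end{equation}
\end{lemma}

\begin{proof}
For the first two formulas, integrate the divergences of $T_{m-1}X^\top$ and $\eta h\,T_{m-1}E$, using $T_{m-1}A=\sigma_mI-T_m$. For the third, we have
\[
\Div(T_{m-1}x^\top)=(n-m+1)\sigma_{m-1}-T_{m-1}(E,E)-m\sigma_m\langle x,\nu\rangle .
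\]
Multiply by $\eta$ and integrate. Then eliminate $T_{m-1}(E,E)$ by \eqref{eq:vertical} with index $m-1$ and $h=y$, or by $|E|^2=1-y^2$ if $m=1$. Finally,
\[
\partial_t(\sigma_m\,dA)=\big((m+1)\sigma_{m+1}v-\tr(T_{m-1}\nabla^2v)\big)dA,
\]
while $\partial_t\eta=\eta'yv$ and $\nabla^2\eta=\eta''E\otimes E-\eta'yA$. Integrating by parts twice gives \eqref{eq:variation}.
\end{proof}

We will also use the flux formula for graphs, which for $m=1$ is the formula used in \cite{Lam,HL}. Orient the graph of $f$ by its downward normal. Then $|E|=|Df|/\sqrt{1+|Df|^2}$, and where $Df\neq0$,
\begin{equation}\label{eq:graph}
\sigma_m(A)=(1+|Df|^2)^{-\frac m2-1}\big[\sigma_m(D^2f)+|Df|^2\sigma_m(D^2f|_{Df^\perp})\big].
\end{equation}
Suppose that $\overline{\Omega}_1\subset\Omega_2$, and that $f$ is constant with positive outward normal derivative on each $\partial\Omega_i$. Integrating $\Div(T_mE)=-(m+1)y\sigma_{m+1}$ over the graph gives
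\begin{equation}\label{eq:flux}
(m+1)\int_{\Omega_2\setminus\Omega_1}\sigma_{m+1}(A)\,dx=\int_{\partial\Omega_2}|E|^{m+1}\sigma_m-\int_{\partial\Omega_1}|E|^{m+1}\sigma_m ,
\end{equation}
where $\sigma_m$ on the right is computed for $\partial\Omega_i\subset\rr^n$.

We rely on two classical existence theorems. A closed hypersurface is \emph{star-shaped} if it is a smooth radial graph over $S^n$, so that $\langle X,\nu\rangle>0$.

\begin{theorem}[\cite{CNS4}]\label{th:CNS}
Let $1\le m\le n$. Let $\psi$ be a smooth positive function on $\{a\le|X|\le b\}\subset\rr^{n+1}$. Suppose that $|X|^m\psi$ is nonincreasing along rays, is at least $\binom nm$ on $\{|X|=a\}$, and is at most $\binom nm$ on $\{|X|=b\}$. Then the annulus contains a smooth, star-shaped, strictly $m$-convex hypersurface on which $\sigma_m=\psi$.
\end{theorem}

\begin{theorem}[\cite{Gerhardt,Urbas}]\label{th:GU}
Let $S_0\subset\rr^{n+1}$ be smooth, star-shaped and strictly $k$-convex, and let $c>0$. The flow $\partial_tX=c\,(\sigma_{k-1}/\sigma_k)\,\nu$ starting at $S_0$ has a smooth solution for all $t\ge0$, which remains star-shaped and strictly $k$-convex.
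\end{theorem}

\section{Enclosing a cone}\label{se:cone}

From now on $1\le k\le n-2$, and we write
\[
j=n-k\ge2 .
\]
The lateral surface of a very tall cone of height $D$ over a $k$-convex domain $\Omega$ has total $\sigma_k$-curvature approximately $\frac Dj\int_{\partial\Omega}\sigma_k$. The next proposition encloses the cone in a much better hypersurface at no extra cost.

\begin{proposition}\label{pr:enclosure}
Let $\Omega\subset\rr^n$ be a domain and let $\delta>0$. There are constants $\epsilon,\rho_0>0$ with the following property. Let $K_D$ be the closed $\epsilon$-neighborhood of $\overline\Omega\times\{D\}$ in $\rr^{n+1}$. For all large $D$ there is a smooth, star-shaped, strictly $(k+1)$-convex hypersurface $S=\partial U$ such that
\begin{enumerate}[(i)]
\item $\tau K_D\subset U$ for all $\tau\in(0,1]$;
\item $\overline U\subset\{|x|<\rho_0\}$;
\item $\displaystyle\int_S\sigma_k\le\frac Dj\left(\int_{\partial\Omega}\sigma_k^++\delta\right)$.
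\end{enumerate}
\end{proposition}

\begin{proof}
Let $\epsilon<\frac12$ be smaller than the normal injectivity radius of $\partial\Omega$, and let $\kappa_i$ be the principal curvatures of $\partial\Omega$. Each point of $\partial K_D$ either lies in the flat part $\Omega\times\{D\pm\epsilon\}$ or has the form
\begin{equation}\label{eq:edge}
P=\big(p+\epsilon s\,\nu(p),\ D\pm\epsilon\sqrt{1-s^2}\big),\qquad p\in\partial\Omega,\quad 0\le s\le1 .
\end{equation}
The solid tube of radius $\epsilon$ about $\partial\Omega\times\{D\}$ is contained in $K_D$. Its boundary is smooth and passes through $P$, where its principal curvatures are $1/\epsilon$ and
\[
\lambda_i=\frac{s\kappa_i}{1+\epsilon s\kappa_i},\qquad i=1,\dots,n-1 .
\]
On the compact shell $Z=\{p+\epsilon s\nu(p)\}\subset\rr^n$, define the continuous function $\phi=\sigma_{k+1}^+(1/\epsilon,\lambda)$. If $(1/\epsilon,\lambda)\in\Gamma_{k+1}$, then $\lambda\in\Gamma_k$. Hence $\epsilon\phi\le\sigma_k^+(\lambda)+\epsilon|\sigma_{k+1}(\lambda)|$, and as $\epsilon\to0$,
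\[
\int_Z\phi\,dx=\int_{\partial\Omega}\int_0^1\epsilon\phi\prod_i(1+\epsilon s\kappa_i)\,ds\le\frac1{k+1}\int_{\partial\Omega}\sigma_k^++o(1).
\]
We can therefore fix $\epsilon$ and a nonnegative function $\psi_0\in C_c^\infty(\rr^n)$ such that
\begin{equation}\label{eq:psi0}
\psi_0>\phi\ \text{ on }Z,\qquad (k+1)\int_{\rr^n}\psi_0\le\int_{\partial\Omega}\sigma_k^++\frac\delta2 .
\end{equation}

Let $\chi$ be a smooth nonincreasing function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\beta$ be a smooth, positive, decreasing function on $[1,\infty)$ with $\beta(1)=\binom n{k+1}+1$ and $\beta(2)=D^{-n}$. Define
\[
\psi(X)=|X|^{-k-1}\left[\chi(|X|-D)\,D^{k+1}\,\psi_0\!\left(\frac{Dx}{z}\right)+\beta(|X|)\right],
\]
where the first term in brackets is taken to be zero for $z\le0$. This function satisfies the hypotheses of Theorem \ref{th:CNS} on $\{1\le|X|\le D+2\}$ with $m=k+1$. Let $S=\partial U$ be the resulting solution of $\sigma_{k+1}=\psi$.

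To prove (i), note that $\tau K_D\subset U$ for small $\tau$. If (i) fails, then for some first $\tau\le1$ the set $\tau K_D\subset\overline U$ touches $S$ at a point $\tau P$, with $P=(x,z)\in\partial K_D$. The point $P$ is not in the flat part, since there we would have $A\le0$. So $P$ has the form \eqref{eq:edge}, and the shape operator of $S$ at $\tau P$ is at most that of the dilated tube. Since $S$ is strictly $(k+1)$-convex,
\[
\psi(\tau P)=\sigma_{k+1}(A)\le\tau^{-k-1}\phi(x).
\]
For large $D$ we have $|P|\le D+1$, so the definition of $\psi$ gives
\[
\psi(\tau P)\ge\tau^{-k-1}(D/|P|)^{k+1}\psi_0(Dx/z).
\]
As $D\to\infty$, the factor multiplying $\tau^{-k-1}$ converges to $\psi_0(x)$, uniformly in $P$. This contradicts \eqref{eq:psi0} for large $D$.

For (ii), choose $\rho_0>2$ so that $\psi_0$ is supported in $\{|x|<\rho_0/2\}$. At a point of $S$ where $|x|$ is largest, comparison with a cylinder gives
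\[
\sigma_{k+1}\ge\tbinom{n-1}{k+1}|x|^{-k-1}\ge|X|^{-k-1}.
\]
If $|x|\ge\rho_0$ there, then $\psi\le D^{-n}|X|^{-k-1}$, which is impossible.

For (iii), we apply \eqref{eq:Minkowski} and integrate in polar coordinates:
\[
j\int_S\sigma_k=(k+1)\int_S\psi\,\langle X,\nu\rangle=(k+1)\int_{S^n}|X|^{j}\,\big(|X|^{k+1}\psi\big).
\]
The term with $\beta$ contributes at most a constant $C(n)$. In the coordinate $x'=Dx/z$, the area element of the upper hemisphere is at most $D^{-n}dx'$. Therefore
\[
j\int_S\sigma_k\le(k+1)(D+2)^jD^{k+1-n}\int_{\rr^n}\psi_0+C(n).
\]
Since $j+k+1-n=1$, statement (iii) follows from \eqref{eq:psi0} when $D$ is large.
\end{proof}

We will need to compare the curvature of $S$ with that of its slices. Write $M_m(z)=\int_{\partial U^z}\sigma_m$ for regular values $z$, and let $M_{-1}=0$.

\begin{lemma}\label{le:slicing}
Let $0\le m\le n-1$, let $S=\partial U$ be strictly $(m+1)$-convex, and let $\eta=\eta(z)\ge0$ be smooth. Then
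\[
\int\eta M_m\,dz\le\int_S\eta\sigma_m+C(m)\int|\eta'|M_{m-1}\,dz .
\]
\end{lemma}

\begin{proof}
The coarea formula gives
\begin{equation}\label{eq:coarea}
\int\eta M_m\,dz=\int_{\{E\ne0\}}\eta\,|E|^{-m-1}T_m(E,E).
\end{equation}
This proves the case $m=0$. For $m\ge1$ and $1<a<2$, let
\[
h(y)=(a^2-y^2)^{-\frac m2}\int_0^y(a^2-s^2)^{\frac m2-1}\,ds .
\]
Then $(a^2-y^2)h'=1+myh$. Replacing the factor $|y|$ in $yh$ by $|s|$ under the integral sign shows that $1+myh\ge a^m(a^2-y^2)^{-m/2}$. Hence
\[
h'\ge(a^2-y^2)^{-\frac m2-1},\qquad(1-y^2)h'-myh\le1,\qquad|h|\le C(m)|E|^{-m}.
\]
Insert these bounds in \eqref{eq:vertical}, in which $\sigma_m$, $T_m$ and $T_{m-1}$ are positive, and let $a\to1$. Since $|E|^{-m-2}\ge|E|^{-m-1}$, the result follows from \eqref{eq:coarea} for $m$ and $m-1$.
\end{proof}

\section{Estimates along the flow}\label{se:flow}

Let $S_t=\partial U_t$ be the solution given by Theorem \ref{th:GU} with speed
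\[
v=\frac jk\,\frac{\sigma_{k-1}}{\sigma_k},
\]
starting from the hypersurface of Proposition \ref{pr:enclosure}. With this normalization, the radius of a cylinder $S^{n-1}\times\rr$ grows like $e^t$, and the radius of a sphere grows like $e^{jt/(j+1)}$. By the maximum principle,
\begin{equation}\label{eq:width}
\overline{U_t}\subset\{|x|\le\rho_0e^t\}.
\end{equation}

Newton's inequality on $S_t$ is an equality for spheres. We need a version that is an equality for cylinders.

\begin{lemma}\label{le:Newton}
Let $A$ be a symmetric endomorphism of $\rr^n$ with $\sigma_k>0$, and let $\Lambda=\frac{2n}{k(j+1)}$. For every vector $\xi$ with $|\xi|\le1$,
\[
(k+1)\sigma_{k+1}\cdot\frac jk\frac{\sigma_{k-1}}{\sigma_k}\le(j-1)\sigma_k+\Lambda\big(\sigma_k-T_k(\xi,\xi)\big).
\]
\end{lemma}

\begin{proof}
First suppose that $|\xi|=1$. By continuity we may assume that $\sigma_{k+1}\ne0$. Consider the polynomials
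\[
q(t)=\sigma_{k+1}(A+tI),\qquad g(t)=\sigma_k\big((A+tI)|_{\xi^\perp}\big).
\]
For real $s$ we have $q+sg=\sigma_{k+1}(A+s\,\xi\otimes\xi+tI)$. This is a multiple of a $t$-derivative of $\det(A+s\,\xi\otimes\xi+tI)$, so it has only real roots. The same is true of $g$. Hence $g/q$ takes no real values in the upper half-plane. Since $g/q\sim\frac{k+1}{nt}$ at infinity, its imaginary part is negative there, and so its poles are simple with positive residues. Thus, if $-\lambda_1,\dots,-\lambda_{k+1}$ are the roots of $q$,
\[
\frac gq=\sum_{i=1}^{k+1}\frac{w_i}{t+\lambda_i},\qquad w_i\ge0,\qquad\sum_iw_i=\frac{k+1}n .
\]

We have $q'(0)=j\sigma_k$ and $q''(0)=j(j+1)\sigma_{k-1}$. Put $a_i=\lambda_i^{-1}q(0)/q'(0)$, so that $\sum a_i=1$, and let $a=\max a_i$. Evaluating at $t=0$,
\begin{gather*}
\frac{j+1}{j}\,\frac{\sigma_{k+1}\sigma_{k-1}}{\sigma_k^2}=\frac{qq''}{q'^2}=1-\sum_ia_i^2\le1-a^2-\frac{(1-a)^2}{k},\\
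\frac{T_k(\xi,\xi)}{\sigma_k}=\frac{jg}{q'}=j\sum_iw_ia_i\le\frac{j(k+1)}{n}\,a .
\end{gather*}
It follows that
\[
\frac{j(k+1)}{k}\,\frac{\sigma_{k+1}\sigma_{k-1}}{\sigma_k^2}+\Lambda\frac{T_k(\xi,\xi)}{\sigma_k}
\le\frac{j(k+1)}{k(j+1)}\left[j\Big(1-a^2-\frac{(1-a)^2}{k}\Big)+2a\right].
\]
The right side is largest at $a=\frac{n}{j(k+1)}$, where it equals
\[
\frac{j^2k+2j+k}{k(j+1)}=j-1+\Lambda .
\]
This proves the lemma for unit vectors.

Averaging over an orthonormal basis shows that the inequality also holds with $T_k(\xi,\xi)$ replaced by $\frac1n\tr T_k=\frac jn\sigma_k>0$, and hence for $\xi=0$. The general case is a convex combination of the cases $|\xi|=1$ and $\xi=0$.
\end{proof}

For the rest of this section we fix $\Omega$, $\delta$ and a time $T$, and we let $D\to\infty$. The symbols $O(\cdot)$ and $o(1)$ refer to this limit and are uniform in $t\in[0,T]$.

\begin{lemma}\label{le:global}
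For $0\le m\le k$, we have $\int_{S_t}\sigma_m=O(D)$ and $\int_0^T\!\int_{S_t}v\sigma_m\,dt=O(D)$.
\end{lemma}

\begin{proof}
By \eqref{eq:variation} with $\eta=1$ and Lemma \ref{le:Newton} with $\xi=0$,
\[
\frac d{dt}\int_{S_t}\sigma_k\le(j-1+\Lambda)\int_{S_t}\sigma_k .
\]
With Proposition \ref{pr:enclosure}(iii), this gives the first bound for $m=k$. By \eqref{eq:horizontal} with $\eta=1$ and \eqref{eq:width}, the same bound follows for all smaller $m$. Also $n|U_t|=\int_{S_t}\langle x,\nu\rangle=O(D)$. The second bound follows because $\int v$ is the time derivative of $|U_t|$, and $m\int v\sigma_m$ is that of $\int\sigma_{m-1}$.
\end{proof}

Fix a nonzero function $\zeta\in C_c^\infty((0,\infty))$ with $\zeta\ge0$, and put $\eta(z)=\zeta(z/D)$. Define the averages
\[
Q_m(t)=\frac{1}{\binom{n-1}{m}\,\omega\,D\int\zeta}\int_{S_t}\eta\sigma_m ,\qquad0\le m\le k .
\]
They are $O(1)$ by Lemma \ref{le:global}. For a cylinder of radius $r$, the average $Q_m$ would equal $r^{n-1-m}$.

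\begin{lemma}\label{le:monotone}
We have
\[
Q_{k-1}(T)=e^{jT}Q_{k-1}(0)+o(1),\qquad Q_k(T)\le e^{(j-1)T}Q_k(0)+o(1).
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:variation} with $m=k-1$ and $m=k$. We have $\eta'=O(1/D)$ and $\eta''=O(1/D^2)$, and $0\le T_{m-1}\le n\sigma_{m-1}I$. By Lemma \ref{le:global}, the terms containing $\eta'$ and $\eta''$ have norm $O(1)$ in $L^1([0,T])$. They are therefore negligible after division by $D$. Since $k\sigma_kv=j\sigma_{k-1}$, the first assertion follows.

For the second, we use Lemma \ref{le:Newton} with $\xi=E$. It suffices to show that
\[
\int_{S_t}\eta\big(\sigma_k-T_k(E,E)\big)=O(1).
\]
By \eqref{eq:vertical} with $h=y$, the left side equals
\[
(k+1)\int_{S_t}\eta\,y^2\sigma_k-\int_{S_t}\eta'y\,T_{k-1}(E,E).
\]
The second integral is $O(1)$. For the first, we use that $S_t$ is star-shaped. On the support of $\eta$ we have $z\ge cD$ for some $c>0$, and $zy=\langle X,\nu\rangle-\langle x,\nu\rangle$. So
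\[
y^2\le|y|\le\frac{\langle X,\nu\rangle+\rho_0e^T}{cD}.
\]
By \eqref{eq:Minkowski} and Lemma \ref{le:global}, both $\int\sigma_k\langle X,\nu\rangle$ and $\int\sigma_k$ are $O(D)$. Hence the first integral is $O(1)$ as well.
\end{proof}

Next we show that the slices become round. The argument is Alexandrov reflection, which was introduced for such flows by B.~Chow and R.~Gulliver \cite{CG}.

\begin{lemma}\label{le:reflection}
If $(x,z)\in\overline{U_T}$ and $|x'|\le|x|-2\rho_0$, then $(x',z)\in\overline{U_T}$.
\end{lemma}

\begin{proof}
Define $u$ on $\rr^{n+1}$ by $u=0$ on $\overline{U_0}$ and $u=t$ on $S_t$. This function is continuous. Outside $\overline{U_0}$ it is smooth, with $|Du|=1/v$. Comparison with spheres shows that $u-\frac{j+1}{j}\log|X|$ is bounded near infinity.

The hyperplane bisecting the segment from $(x,z)$ to $(x',z)$ is vertical. Its distance from the origin is
\[
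\frac{|x|^2-|x'|^2}{2|x-x'|}\ge\rho_0 .
\]
Let $H$ be the closed half-space that it bounds and that contains $(x,z)$. Then $H$ is disjoint from $\overline{U_0}$. Let $\tilde u$ be the composition of $u$ with the reflection in $\partial H$. It suffices to prove that $\tilde u\le(1+\gamma)u$ on $H$ for every $\gamma>0$.

The function $\tilde u-(1+\gamma)u$ is negative on $\partial H$ and near infinity. Suppose that it has a positive maximum. Near the maximum point both functions are positive, hence smooth. At that point $D\tilde u=(1+\gamma)Du$, and the shape operators of the two level sets satisfy $\tilde A\le A$. Both lie in $\Gamma_k$, so the speeds satisfy $\tilde v\ge v$. This means that $|D\tilde u|\le|Du|$, a contradiction.
\end{proof}

\begin{lemma}\label{le:round}
Let $0<\theta<1$, and let $b$ be bounded above and away from zero independently of $D$. Suppose that $B_{\theta b}\subset\overline{U_T^z}\subset\overline{B_b}$ for almost every $z$ in the support of $\eta$. Then
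\[
Q_{k-1}(0)^{j-1}\le\theta^{1-n}\,Q_k(0)^{j}+o(1).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:horizontal}, Lemma \ref{le:global} and the identity $(n-m)\binom{n-1}{m-1}=m\binom{n-1}{m}$,
\begin{equation}\label{eq:chain}
Q_{m-1}(T)\le b\,Q_m(T)+o(1)\qquad\text{for }1\le m\le k .
\end{equation}
Almost every slice in question encloses $B_{\theta b}$, so its boundary has area at least $\omega(\theta b)^{n-1}$. By the coarea formula, $Q_0(T)\ge(\theta b)^{n-1}$. Iterating \eqref{eq:chain} gives $Q_k(T)\ge\theta^{n-1}b^{j-1}-o(1)$. Using \eqref{eq:chain} once more,
\[
Q_{k-1}(T)^{j-1}\le b^{j-1}Q_k(T)^{j-1}+o(1)\le\theta^{1-n}Q_k(T)^j+o(1).
\]
Now apply Lemma \ref{le:monotone}. The factors $e^{j(j-1)T}$ on the two sides cancel.
\end{proof}

\section{The Alexandrov--Fenchel inequalities}\label{se:proofs}

\begin{theorem}\label{th:step}
For every domain $\Omega\subset\rr^n$ and $1\le k\le n-2$, we have $r_{k-1}^*(\Omega)\le r_k(\Omega)$.
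\end{theorem}

\begin{proof}
Fix a small $\delta>0$, and let $\epsilon,\rho_0$ be given by Proposition \ref{pr:enclosure}. Choose $T$ so that
\[
\delta\epsilon\,e^{jT/(j+1)}\ge2\rho_0/\delta .
\]
For $\tau\in[\delta,1]$, let
\[
b(\tau)=\max\{|x|:(x,\tau D)\in\overline{U_T}\}.
\]
The domain $U_0$ contains a ball of radius $\tau\epsilon$ centered at height $\tau D$. By comparison with spheres and by \eqref{eq:width},
\[
2\rho_0/\delta\le b(\tau)\le\rho_0e^T .
\]
Lemma \ref{le:reflection} then shows that the slice of $\overline{U_T}$ at height $\tau D$ contains the ball of radius $(1-\delta)b(\tau)$ about the origin. Since $S_T$ is star-shaped, $b(\tau)/\tau$ is nonincreasing.

Divide $[\delta,1]$ into intervals $I_i=[\tau_i,\tau_{i+1}]$ of equal length $\ell\le\delta^2$. Call $I_i$ \emph{good} if
\[
\frac{b(\tau_i)}{\tau_i}\le(1+\delta)\frac{b(\tau_{i+1})}{\tau_{i+1}} .
\]
The monotone function $b(\tau)/\tau$ lies between positive constants that do not depend on $D$ or $\ell$. So the number of intervals that are not good is bounded independently of $D$ and $\ell$. We fix $\ell$ so small that their total length is at most $\delta$. If $I_i$ is good, then
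\[
(1+\delta)^{-1}b(\tau_i)\le b(\tau)\le(1+\delta)b(\tau_i)\qquad\text{for }\tau\in I_i .
\]
For each $i$, choose $\zeta_i\in C_c^\infty(I_i)$ with $0\le\zeta_i\le1$ and $\int\zeta_i\ge(1-\delta)\ell$. Let $Q_m^i$ denote the corresponding averages. We now let $D\to\infty$. There are finitely many $\zeta_i$, so all error terms are uniform in $i$.

For each good interval, Lemma \ref{le:round} applies with $b=(1+\delta)b(\tau_i)$ and $\theta=(1-\delta)(1+\delta)^{-2}$. On the other hand, for almost every $\tau\in I_i$ the slice $U_0^{\tau D}$ is a strictly $k$-convex domain that contains $\tau\overline\Omega$. Writing $r^*=r^*_{k-1}(\Omega)$, we therefore have
\[
M_{k-1}(\tau D)\ge\tbinom{n-1}{k-1}\,\omega\,(\tau_ir^*)^j .
\]
Lemma \ref{le:slicing} with $\eta=1$ and Lemma \ref{le:global} give $\int M_{k-2}\,dz=O(D)$. Applying Lemma \ref{le:slicing} again, with $m=k-1$ and $\eta=\zeta_i(z/D)$, we obtain $Q_{k-1}^i(0)\ge(\tau_ir^*)^j-o(1)$. Hence for each good interval,
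\[
Q_k^i(0)\ge\theta^{\frac{n-1}{j}}(\tau_ir^*)^{j-1}-o(1).
\]
Multiply by $\int\zeta_i$ and sum over the good intervals. Since $\sum\zeta_i\le1$ and $\sigma_k>0$ on $S_0$,
\[
\frac{1}{\binom{n-1}{k}\omega D}\int_{S_0}\sigma_k\ \ge\ (1-\delta)\,\theta^{\frac{n-1}{j}}\,(r^*)^{j-1}\sum_{I_i\text{ good}}\tau_i^{j-1}\ell-o(1).
\]
The last sum is at least $\frac1j-C(n)\delta$. By Proposition \ref{pr:enclosure}(iii), the left side is at most $\frac1j(r_k(\Omega)^{j-1}+\delta)$. Letting $D\to\infty$ and then $\delta\to0$ completes the proof.
\end{proof}

We next give a condition under which $r_l\le r_l^*$.

\begin{lemma}\label{le:monotonicity}
Let $0\le l\le n-2$, and let $\Omega,\Omega'$ be domains with $\overline\Omega\subset\Omega'$.
\begin{enumerate}[(i)]
\item Suppose that $w$ is $(l+2)$-convex on $\overline{\Omega'}\setminus\Omega$, and is constant with positive outward normal derivative on each of $\partial\Omega$ and $\partial\Omega'$. Then
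\[
\int_{\partial\Omega'}\sigma_l-\int_{\partial\Omega}\sigma_l\ge(l+1)\int_{(\Omega'\setminus\Omega)\cap\{Dw\ne0\}}\sigma_{l+1}\,dx\ge0,
\]
where $\sigma_{l+1}$ is computed for the level sets of $w$.
\item Suppose that $u$ is $(l+2)$-convex on a convex open set containing $\overline\Omega$, with $u=0$ and $\partial_\nu u>0$ on $\partial\Omega$. If $\Omega'$ is strictly $(l+1)$-convex, then $r_l(\Omega)\le r_l(\Omega')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply \eqref{eq:flux} with $m=l$ to the graph of $Lw$. By \eqref{eq:graph}, the integrand on the left is nonnegative. Where $Dw\ne0$, it converges to $\sigma_{l+1}$ of the level set as $L\to\infty$. Fatou's lemma gives the result.

For (ii), recall that the regularized maximum of two $m$-convex functions is $m$-convex. Indeed, its Hessian is a convex combination of the two Hessians plus a positive semidefinite term. Take the regularized maximum of $u$ with a smooth convex function that is very negative near $\overline\Omega$ and very large outside a slightly larger convex set. This extends $u$ to an $(l+2)$-convex function on $\rr^n$, without changing it near $\overline\Omega$.

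Let $d$ be the signed distance to $\partial\Omega'$, negative inside. On a thin collar $\{-2a\le d\le0\}$ disjoint from $\overline\Omega$, the function $u'=e^{\lambda d}-e^{-\lambda a}$ is $(l+2)$-convex when $\lambda$ is large. For large $L$, we have $Lu'<u$ on $\{d=-2a\}$ and $Lu'>u$ on $\partial\Omega'$. So the regularized maximum of $u$ and $Lu'$ on the collar, extended inward by $u$, is a function $w$ as in (i).
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:volume} and \ref{th:main}]
Let $l\le n-4$, and let $\Omega'\supset\overline\Omega$ be a domain. By Theorem \ref{th:step}, $r_l^*(\Omega)\le r_l^*(\Omega')\le r_{l+1}(\Omega')$. Taking the infimum over strictly $(l+2)$-convex $\Omega'$ gives $r_l^*(\Omega)\le r_{l+1}^*(\Omega)$. The isoperimetric inequality gives $r_{-1}(\Omega)\le r_0^*(\Omega)$. Thus
\[
r_{-1}(\Omega)\le r_0^*(\Omega)\le\dots\le r_{k-1}^*(\Omega)\le r_k(\Omega).
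\]
Case (a) of Theorem \ref{th:main} follows from the definition of outward-minimizing, and case (b) follows from Lemma \ref{le:monotonicity}(ii).

It remains to treat equality. Suppose that $r_l(\Omega)=r_k(\Omega)=1$, where either $l=-1$, or $l\ge0$ and (b) holds. Let $G\subset\partial\Omega$ be the open set where $A\in\Gamma_k$.

We claim that $G$ meets every component of $\partial\Omega$. If $l=-1$, the complement of $\overline\Omega$ has no bounded component, since filling one in would increase $r_{-1}$ without increasing $r_k$. In case (b) it has none either, since its boundary would contain a point where all principal curvatures are negative. In both cases $\nu$ points out of the region enclosed by each component of $\partial\Omega$. So each component has a point where $A>0$, which proves the claim.

The inequality $r_l\le r_k$ continues to hold under small variations of $\partial\Omega$ that are compactly supported in $G$. This is clear for $l=-1$. In case (b), the function $e^{\lambda u}-1$ is $(k+1)$-convex, and for large $\lambda$ its Hessian lies in $\Gamma_{k+1}$ near any given compact subset of $G$. It can therefore be perturbed there with either sign. Under a variation with normal speed $\varphi$, the derivative of $r_m$ is $\omega^{-1}\int p_{m+1}\varphi$ for $m=l,k$. Hence
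\[
p_{k+1}=p_{l+1}>0\quad\text{on }G .
\]
By Newton's inequalities, the sequence $\log p_i$, $0\le i\le k+1$, is concave. It starts at $0$ and takes equal values at $l+1$ and $k+1$. It follows that $p_i\ge1$ on $G$ for all $i\le k+1$. So $G$ is closed, and therefore $G=\partial\Omega$.

If $l=-1$, then $|\partial\Omega|\le\int p_k=\omega$, so equality holds in the isoperimetric inequality and $\Omega$ is a ball. If $l\ge0$, concavity gives $p_l\le p_{l+1}=p_{k+1}\le p_k$. Since $\int p_l=\int p_k$, we conclude that $p_l=p_{l+1}=\dots=p_{k+1}$. By the equality case of Newton's inequality, $\partial\Omega$ is a union of unit spheres. There is only one of them, because $r_k(\Omega)=1$.
\end{proof}

\section{The mass of graphical hypersurfaces}\label{se:graphs}

We continue to assume that $1\le k\le n-2$ and to write $j=n-k$.

\begin{definition}
Let $\Omega\subset\rr^n$ be a domain with connected complement, or the empty set. Let $f\ge0$ be a continuous function on $\rr^n$ that vanishes on $\overline\Omega$ and is smooth on $\rr^n\setminus\overline\Omega$. We say that $f$ is \emph{$k$-admissible} if the following conditions hold.
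\begin{enumerate}[(i)]
\item $f(x)\to h_\infty\in(0,\infty]$ as $|x|\to\infty$, and $f<h_\infty$ everywhere.
\item The graph of $f$ over $\rr^n\setminus\overline\Omega$ is $(k+1)$-convex with respect to its downward normal.
\item If $\Omega$ is empty, then $\min f=0$. Otherwise $f>0$ outside $\overline\Omega$, and the graph extends to a smooth hypersurface with boundary that is vertical along $\partial\Omega\times\{0\}$. In this case we call $\partial\Omega$ the \emph{horizon}.
\end{enumerate}
For a regular value $h\in(0,h_\infty)$, let $\Omega_h=\{f<h\}$ and
\[
\mu(h)=\frac1\omega\int_{\partial\Omega_h}\left(\frac{|Df|^2}{1+|Df|^2}\right)^{\frac{k+1}2}p_k .
\]
By \eqref{eq:flux}, $\mu(h)$ is nondecreasing. The \emph{mass} of $f$ is $\mu=\lim_{h\to h_\infty}\mu(h)$.
\end{definition}

When $k=1$, condition (ii) says that the scalar curvature and the mean curvature of the graph are nonnegative. Under the usual decay assumptions, $\mu$ is then twice the ADM mass \cite{Lam,HL}. For odd $k$, the function $\sigma_{k+1}$ is a multiple of a Gauss--Bonnet curvature, and under the decay assumptions of \cite{GWW} the mass $\mu$ is a constant multiple of the Gauss--Bonnet--Chern mass. A Penrose inequality for graphs with convex horizon is proved in that paper.

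\begin{theorem}\label{th:Penrose}
If $f$ is $k$-admissible with horizon $\partial\Omega$, then
\[
\mu\ge\left(\frac{|\partial\Omega|}{\omega}\right)^{\frac{n-1-k}{n-1}}+\frac{k+1}{\binom{n-1}{k}\omega}\int_{\rr^n\setminus\Omega}\sigma_{k+1}(A)\,dx .
\]
Equality holds for rotationally symmetric graphs.
\end{theorem}

\begin{proof}
The graph is vertical along the horizon, so the shape operator of $\partial\Omega$ is a restriction of that of the graph. Hence $\Omega$ is $k$-convex. Formula \eqref{eq:flux}, with $|E|=1$ on $\partial\Omega$, gives
\begin{equation}\label{eq:horizon}
\mu=r_k(\Omega)^{n-1-k}+\frac{k+1}{\binom{n-1}{k}\omega}\int_{\rr^n\setminus\Omega}\sigma_{k+1}(A)\,dx .
\end{equation}
The vector field $Df/\sqrt{1+|Df|^2}$ has length at most one, equals $\nu$ on $\partial\Omega$, and has divergence $\sigma_1(A)\ge0$. By the divergence theorem, $\partial\Omega$ is outward-minimizing. The result follows from Theorem \ref{th:main}(a).
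\end{proof}

The proof of the next theorem follows the scheme of \cite{HL}, with $r_{k-1}$ in place of the area of the level sets.

\begin{theorem}\label{th:stability}
Let $n>2k+2$, and let $f$ be $k$-admissible with mass $\mu\in(0,\infty)$. There is a height $h_0\ge0$ such that
\[
\sup f-h_0\le C(n)\,\mu^{\frac1{n-1-k}},\qquad|\Omega\cup\{f<h_0\}|\le C(n)\,\mu^{\frac n{n-1-k}} .
\]
Consequently, in any ball of radius $\rho$, the flat distance between the graph of $f$ and the hyperplane $\{z=h_0\}$ is at most
\[
C(n)\Big[\rho^n\mu^{\frac1{n-1-k}}+(\rho+1)\mu^{\frac n{n-1-k}}\Big].
\]
\end{theorem}

\begin{proof}
We first check that Theorem \ref{th:main}(b) applies to $\Omega_h$. Where $Df\ne0$, the form $B=D^2f|_{Df^\perp}$ lies in $\overline\Gamma_k$. For $m\le k+1$ we have $\sigma_m(B)\le C|B|\sigma_{m-1}(B)$. This is trivial if $\sigma_m(B)\le0$, and otherwise it follows from $m\sigma_m=\tr(BT_{m-1})$ and $T_{m-1}>0$. By \eqref{eq:graph} and condition (ii),
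\begin{align*}
\sigma_m(D^2f+\lambda\,Df\otimes Df)&=\sigma_m(D^2f)+\lambda|Df|^2\sigma_{m-1}(B)\\
&\ge|Df|^2\big(\lambda\sigma_{m-1}(B)-\sigma_m(B)\big),
\end{align*}
which is nonnegative when $\lambda\ge C|D^2f|$. Where $Df=0$, we have $D^2f=A\in\overline\Gamma_{k+1}$. Given $h>0$, let $\chi$ be a smooth function that vanishes on $(-\infty,h/2]$ and satisfies $\chi'>0$ and $\chi''\ge\lambda\chi'$ on $(h/2,\infty)$. For large $\lambda$, the function $\chi(f)$ is then $(k+1)$-convex on any given ball.

Write $r(h)=r_{k-1}(\Omega_h)$ and $a(h)=\omega^{-1}\int_{\partial\Omega_h}p_k$ for regular values $h$. Theorem \ref{th:main}(b) gives $a\ge r^{j-1}$. By Lemma \ref{le:monotonicity}(i) applied to $\chi(f)$ and the coarea formula, $r$ is nondecreasing, and for almost every $h$,
\[
r^{j-1}r'\ge\frac1\omega\int_{\partial\Omega_h}\frac{p_k}{|Df|}.
\]
We have $1/|Df|\ge1/|E|-1$ and $\omega^{-1}\int_{\partial\Omega_h}|E|^{k+1}p_k\le\mu$. Jensen's inequality therefore gives
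\[
r^{j-1}r'\ge a\Big[(a/\mu)^{\frac1{k+1}}-1\Big].
\]
Let $\bar r=(2^{k+1}\mu)^{1/(j-1)}$. Let $h_0$ be the supremum of the regular values $h$ with $r(h)\le\bar r$, or $h_0=0$ if there are none. For almost every $h\in(h_0,h_\infty)$,
\[
r'\ge\tfrac12\,\mu^{-\frac1{k+1}}\,r^{\frac{j-1}{k+1}} .
\]
The exponent of $r$ exceeds $1$ because $n>2k+2$. Since $r$ is monotone, we may integrate this inequality to obtain $h_\infty-h_0\le C(n)\bar r$.

For regular $h<h_0$ we have $r_{-1}(\Omega_h)\le r(h)\le\bar r$, by Theorem \ref{th:volume} or, if $k=1$, by the isoperimetric inequality. If $\Omega$ is nonempty, then Theorem \ref{th:volume} and \eqref{eq:horizon} give $r_{-1}(\Omega)\le r_k(\Omega)\le\bar r$. This proves the volume bound.

Finally, the graph of $f$ differs from the hyperplane by the region $\Omega\times\{0\}$ and the boundary of the region lying between $\{z=f\}$ and $\{z=h_0\}$. Within a ball of radius $\rho$, the part of the latter region above height $h_0$ has volume at most $C(n)\rho^n(\sup f-h_0)$. The part below has volume at most $2\rho\,|\{f<h_0\}|$. Adding these to $|\Omega|$ gives the bound on the flat distance.
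\end{proof}

\end{document}
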